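\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{palatino}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ker}{Ker}
\def\PP{\mathbf{P}}
\def\OO{\mathcal{O}}
\def\cB{\mathcal{B}}
\def\cG{\mathcal{G}}
\def\cI{\mathcal{I}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}

\title{Normal bundles of canonical curves lying on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

For a smooth non-hyperelliptic complex curve $C$ of genus $g$, let $N_C$ be the normal bundle of the canonical embedding $C\subset\PP^{g-1}$. The twisted conormal bundle $R:=N_C^\vee\otimes K_C$ is the kernel of the evaluation of holomorphic forms on first order jets:
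\begin{equation}\label{eq:R}
0\longrightarrow R\longrightarrow H^0(C,K_C)\otimes\OO_C\longrightarrow P^1_C(K_C)\longrightarrow 0.
\end{equation}
It has rank $g-2$ and slope $-6-\frac{6}{g-2}$.

Aprodu, Farkas and Ortega \cite{AFO} proved that in genus $7$ the bundle $N_C$ is stable precisely when $C$ has gonality at least $5$. They conjectured stability for the general curve of every genus $g\geq 7$, and asked whether their description of the unstable curves has an analogue in higher genus. Bruns \cite{B} settled both problems in genus $8$. Coskun, Larson and Vogt \cite{CLV1} proved by degeneration that $N_C$ is semistable for a general curve of genus $g\geq 7$, hence stable when $g\equiv 1,3 \bmod 6$. Harder-Narasimhan filtrations for general trigonal and tetragonal curves are computed in \cite{F1}, \cite{F2}, and embeddings of large degree are treated in \cite{DS}. The determination of the unstable canonical curves is listed as an open problem in \cite{CLV2}. Beyond genus $8$, we know of no criterion which guarantees that a \emph{given} smooth curve has stable normal bundle.

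We show that the genus $7$ criterion holds unchanged for curves of large genus on arbitrary $K3$ surfaces.

\begin{thm}\label{K3}
There is an integer $g_0$ with the following property. Let $C$ be a smooth non-hyperelliptic curve of genus $g\geq g_0$ lying on a $K3$ surface. Then $N_C$ is stable if and only if $C$ has gonality at least $5$.
\end{thm}

Neither the surface nor the curve is assumed to be general, and there is no condition on the Picard group. In particular, in genus $g\geq g_0$ the conjecture of \cite{AFO} is verified by each of Lazarsfeld's Brill-Noether general curves \cite{L}. For other surfaces, the answer is governed by the sign of the canonical class.

\begin{thm}\label{surf}
Let $A$ be an ample divisor on a smooth projective surface $S$. There is an integer $n_0$ such that for $n\geq n_0$ and every smooth curve $C\in|nA|$ the following hold.
\begin{enumerate}
\item[(i)] If $K_S\cdot A\geq 0$, then $N_C$ is stable.
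\item[(ii)] If $K_S\cdot A<0$, then $N_C$ is not semistable. If moreover $S$ is rational, then $N_C/N_{C/S}$ is stable, and $0\subset N_{C/S}\subset N_C$ is the Harder-Narasimhan filtration.
\end{enumerate}
\end{thm}

Part (ii) applies to all smooth plane curves of large degree, so on the whole of $\mathcal M_g$ no fixed lower bound on the gonality implies stability. Since a surface has non-negative Kodaira dimension exactly when $K_S\cdot A\geq 0$ for all ample $A$, we also obtain:

\begin{cor}
A smooth projective surface $S$ has non-negative Kodaira dimension if and only if, for every ample divisor $A$ and all $n\gg 0$, the smooth curves in $|nA|$ have stable canonical normal bundle.
\end{cor}

The proofs are asymptotic. We do not compute $g_0$ or $n_0$, and the description of the unstable locus in all of $\mathcal M_g$ remains open.

Both theorems are proved together. To a destabilizing subbundle of $R$ we attach a Lazarsfeld-Mukai bundle on $S$, and we extract from it a subsheaf $M$ of the twisted conormal sheaf of $S$ in the adjoint embedding. The main point is the approximate inequality $\ch_2(M)\leq -3\rk(M)$, where $3$ is the length of a double point on a surface. It forces the subbundle to be close to the conormal bundle of a projection of $S$ from a small linear space, and such projections have too little ramification to destabilize. When $C$ has bounded gonality, the inequality comes from an elliptic pencil of degree $k$ on $C$, and it appears multiplied by $k-4$. This explains the threshold in Theorem \ref{K3}.

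Several tools are borrowed. The bundles are those of \cite{L} and \cite{M}, in higher rank. Applying Bogomolov's inequality to an elementary modification is the method of \cite{AFO} and of the restriction theorems in \cite{HL}, \cite{La}. Proposition \ref{clifford} is a crude analogue, on any surface, of the Clifford inequalities of Feyzbakhsh and Li \cite{FL}. Lemma \ref{inner} is modelled on the filtration of the conormal bundle of a curve by projections from general points \cite{EL}.

\section{Lazarsfeld-Mukai bundles of higher rank}

\subsection{The setting}
Let $C$ be a smooth irreducible curve of genus $g$ on a smooth projective surface $S$, with $h:=C^2>0$. We put
$$H:=K_S+C,\qquad W:=H^0(S,H),\qquad \gamma:=\min\{D\cdot C: D\neq 0 \text{ effective and nef}\}.$$
An irreducible curve through a very general point of $S$ is nef, so it meets $C$ at least $\gamma$ times. In particular, for a subspace $U\subset W$,
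\begin{equation}\label{eq:pencil}
\text{if $U$ maps $S$ onto a curve, then }\ (\dim U-1)\gamma\leq H\cdot C=2g-2.
\end{equation}
Let $\cP:=P^1_S(H)$ be the bundle of principal parts, an extension of $\OO_S(H)$ by $\Omega_S(H)$, and let $j:\OO_S(H)\to\cP$ be the jet operator. There is an exact sequence
\begin{equation}\label{eq:P}
0\longrightarrow K_S|_C\longrightarrow \cP|_C\longrightarrow P^1_C(K_C)\longrightarrow 0,
\end{equation}
so $\deg(\cP|_C)=6g-6+K_S\cdot C$.

We work with a sequence of pairs $(S,C)$ with $g\to\infty$, of one of two types:
\begin{enumerate}
\item[(K)] $S$ is a varying $K3$ surface and $C$ has gonality at least $5$;
\item[(P)] $(S,A)$ is a fixed polarized surface and $C\in|nA|$.
\end{enumerate}
All objects depend on the term of the sequence, the symbols $O$ and $o$ refer to it, and assertions are made for all but finitely many terms. In both cases
$$\gamma\geq 5,\qquad K_S\cdot C=o(g),\qquad h=2g+o(g),\qquad \dim W=g+p_g(S)-q(S)=g+O(1).$$
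Indeed, $\gamma\geq n$ in case (P), while on a $K3$ surface every non-zero effective nef divisor moves. It suffices to exclude sequences of counterexamples. Passing to a subsequence, we may therefore assume that either $\gamma\to\infty$, or we are in case (K) and $\gamma=k\geq 5$ is constant.

We call the latter the \emph{elliptic case}. There, a divisor computing $\gamma$ has square zero by the Hodge index theorem, so it is the class $f$ of an elliptic pencil. Consider the $\mathbb Q$-divisor
$$L:=H-\theta f,\qquad \theta:=\frac{g-1}{k}-k.$$
Then $L^2=2k^2$, $L\cdot f=k$ and $L\cdot H=g-1+k^2$. Projecting a class $D$ orthogonally to the hyperbolic plane spanned by $L$ and $f$, we get
\begin{equation}\label{eq:hodge}
kD^2\leq 2(D\cdot f)(D\cdot L)-2k(D\cdot f)^2.
\end{equation}
The class $L$ is nef. Indeed, an irreducible curve $D$ with $D\cdot f=0$ has $D\cdot L=D\cdot H\geq0$, and if $D\cdot f>0$ we use (\ref{eq:hodge}) and $D^2\geq -2$.

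\subsection{Sections of bundles of small degree}
For a sheaf $\cG$ on $S$ we set
$$d(\cG):=c_1(\cG)\cdot C,\qquad w(\cG):=\ch_2(\cG)+\tfrac12 d(\cG).$$
A vector bundle $E$ on $C$, viewed on $S$, has $d(E)=h\rk(E)$ and $w(E)=\deg(E)$. Slopes on $S$ are taken with respect to $C$, unless another nef class is indicated.

Bogomolov's inequality $\ch_2\leq c_1^2/(2\rk)$ holds for torsion free sheaves which are semistable with respect to a nef and big class, by \cite[Theorem 7.3.3]{HL}. Together with the Hodge index theorem it shows that, if the Harder-Narasimhan factors of a torsion free sheaf $\cG$ have ranks $r_i$ and slopes $x_ih$, then
\begin{equation}\label{eq:bog}
\ch_2(\cG)\leq \frac h2\sum r_ix_i^2,\qquad w(\cG)\leq \frac h2\sum r_ix_i(1+x_i).
\end{equation}

Let $E$ be a vector bundle on $C$, generated by a subspace $U\subset H^0(C,E)$. Its (dual) \emph{Lazarsfeld-Mukai bundle} is $F:=\Ker\{U\otimes\OO_S\to E\}$. Since $U\otimes\OO_S(-C)\subset F\subset U\otimes\OO_S$, its Harder-Narasimhan factors have slopes $-y_ih$ with $0\leq y_i\leq 1$. If $r_i$ are their ranks, then $w(F)=-\deg(E)$ and (\ref{eq:bog}) give
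\begin{equation}\label{eq:LM}
\sum r_i=\dim U,\qquad \sum r_iy_i=\rk(E),\qquad h\sum r_iy_i(1-y_i)\leq 2\deg(E).
\end{equation}

\begin{lem}\label{sections}
Let $\cB$ be a torsion free sheaf on $S$, generated by $U\subset H^0(S,\cB)$. Then either $\dim U-\rk(\cB)\leq 2d(\cB)^2/h$, or $U\otimes\OO_S\to\cB$ is the pull-back of a quotient bundle under a fibration $\pi:S\to\Gamma$ over a smooth curve, and $\dim U-\rk(\cB)\leq d(\cB)/\gamma$.
\end{lem}

\begin{proof}
Put $r:=\rk(\cB)$ and $D:=c_1(\cB)$; we may assume $r>0$. Away from a finite set, $r-1$ general sections span a subbundle with quotient $\OO_S(D)$. Hence $\dim U-r\leq h^0(D)-1$. The sections coming from $\bigwedge^rU$ generate $\OO_S(D)$ away from a finite set, so $D^2\geq0$. The case $D=0$ is clear.

Suppose $D^2>0$. Either $|D|$ maps $S$ onto a surface and $h^0(D)\leq D^2+2$, or $D\equiv mP$ with $m\geq h^0(D)-1$ and $P^2\geq 1$. In both cases $h^0(D)-1\leq 2D^2\leq 2d(\cB)^2/h$.

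If $D^2=0$ and $D\neq0$, the system $\bigwedge^rU$ has no base points. Thus $\cB$ is the pull-back of the universal quotient under a morphism to a Grassmannian, whose image is a curve. Let $\pi$ be its Stein factorization and write $D=\pi^*D'$. Then $h^0(D)-1\leq\deg(D')\leq d(\cB)/\gamma$.
\end{proof}

\begin{prop}\label{clifford}
Let $E$ be a bundle on $C$ of degree $e<h/4$, generated by $U\subset H^0(C,E)$. Then one of the following holds:
\begin{enumerate}
\item[(a)] $\dim U-\rk(E)\leq 32e^2/h$;
\item[(b)] $\dim U-\rk(E)\leq e/\gamma$, and the quotient $U\otimes\OO_C\to E$ is pulled back from the base of a fibration $\pi:S\to\Gamma$.
\end{enumerate}
In particular, $\dim U-\rk(E)\leq e/5$ whenever $e\leq h/160$.
\end{prop}

\begin{proof}
Let $F_1\subset F$ be the part of the Harder-Narasimhan filtration with $y_i\leq\frac12$, and put
$$e_1:=h\sum_{y_i\leq 1/2}r_iy_i,\qquad e_2:=h\sum_{y_i>1/2}r_i(1-y_i).$$
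By (\ref{eq:LM}) we have $e_1+e_2\leq 4e<h$ and $h\rk(E)=h\rk(F/F_1)+e_1-e_2$. So $\cB:=(U\otimes\OO_S)/F_1$ has the same rank as $E$, and $d(\cB)=e_1$. Its torsion embeds in $E$. If it were non-zero, it would contribute at least $h$ to $d(\cB)$, while the torsion free quotient is globally generated and has $d\geq0$. Hence $\cB$ is torsion free and Lemma \ref{sections} applies. In its first case we get (a). In its second case the surjection $\cB|_C\to E$ is an isomorphism, so $e_1=e$ and we get (b).
\end{proof}

\section{Ramification of projections of the adjoint surface}

We bound the ramification along $C$ of a projection of $S$ from a small linear space.

\begin{prop}\label{ram}
Let $U\subset W$ be a subspace of codimension $a=o(g)$. Then the cokernel of $U\otimes\OO_C\to\cP|_C$ has finite length, at most $5a$. In particular, $W\otimes\OO_C\to\cP|_C$ is surjective.
\end{prop}

Suppose that this fails along a subsequence. Then $j(U)$ lies in a subsheaf $\Lambda\subset\cP|_C$ of colength exactly $l:=5a+1$. We derive a contradiction for each type of sequence.

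\subsection{The case of a fixed surface}
Let $\Delta\subset C$ be a divisor of degree $l$ annihilating $Z:=(\cP|_C)/\Lambda$. The image $I\subset Z$ of $j(W)$ has dimension at most $a$. Fix a very ample divisor $G$ with $H^1(S,G)=0$, independent of $n$. Choose $s_0,s_1,s_2\in H^0(S,G)$ so that, on the support of $\Delta$, the section $s_0$ does not vanish and the functions $x:=s_1/s_0$, $y:=s_2/s_0$ have independent differentials. For $u\in H^0(S,H-G)$, the space $I+xI+yI$ contains the classes of
$$j(s_0u),\qquad j(s_1u)-xj(s_0u)=s_0u\,dx,\qquad j(s_2u)-yj(s_0u)=s_0u\,dy.$$
Therefore $l\leq 3a+3\kappa$, where $\kappa$ is the corank of the restriction of $H^0(S,H-G)$ to $\Delta$. It is enough to show that $\kappa\leq l/8$, since then $l\leq 24a/5$.

There is a constant $c>0$ such that $H-G-lG$ is globally generated for $l\leq cn$. In this range $\kappa=0$, because $lG$ separates subschemes of length $l$. Suppose $l>cn$. Since $H^1(S,K_S-G)=0$, the space $H^0(S,H-G)$ surjects onto $H^0(C,K_C(-G))$, so $\kappa\leq h^0(C,\OO_C(G+\Delta))-1$. The degree of $\OO_C(G+\Delta)$ is $O(l)$, hence $o(g)$. As $\gamma\to\infty$, Proposition \ref{clifford}, applied after removing base points, gives $\kappa=o(l)$. \qed

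\subsection{The $K3$ case}
Let $U^2\subset H^0(S,2H)$ be the span of the products of two elements of $U$. We estimate its codimension in two ways.

\medskip

{\em Step 1. The codimension of $U^2$ is at least $4l/5$.}
At a point $p\in C$, trivialize $H$ and take formal coordinates $z,y$ with $C=\{y=0\}$. Write $\OO=\mathbb C[[z]]$ and $\Omega=\OO\,dz\oplus\OO\,dy$. Then $\cP|_C$ becomes the algebra $\OO\oplus\Omega$, in which $\Omega$ has square zero, and $j$ is multiplicative. We have
$$\Lambda=\OO\cdot(z^b,\eta)\oplus\Lambda_0,\qquad \Lambda^2=\OO\cdot(z^{2b},2z^b\eta)\oplus z^b\Lambda_0,$$
where $\Lambda_0\subset\Omega$ has some colength $c$. So $\Lambda$ has colength $b+c$, while $\Lambda^2$ has colength $4b+c$ and contains $z^{2b+c}(\OO\oplus\Omega)$.

The jets of formal functions form the kernel of the surjection
$$\partial:\OO\oplus\Omega\to\OO,\qquad \partial(\varphi,\alpha\,dz+\beta\,dy):=\varphi'-\alpha .$$
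The space $\partial(\Lambda^2)$ contains $z^{b+c}\OO$, as well as $z^{2b}\varphi'+\psi\varphi$ for all $\varphi\in\OO$, where $\psi\in\OO$ is fixed. Take $\varphi=z^i$ with $i\geq0$. If $\mathrm{ord}(\psi)<2b-1$, this series has order $i+\mathrm{ord}(\psi)$. Otherwise it has order $i+2b-1$, except for at most one $i$. Thus $\partial(\Lambda^2)$ has codimension at most $2b$, and the jets span a subspace of dimension at least $2b+c$ in $(\OO\oplus\Omega)/\Lambda^2$.

Put $\Delta:=\sum_p(2b_p+c_p)p$ and $m:=\deg(\Delta)$, so that $l\leq m\leq 2l$. We have obtained a linear map of rank at least $m$
$$H^0\bigl(\OO_S(2H)\otimes\OO_S/\cI_{\Delta/S}^2\bigr)\longrightarrow H^0\bigl((P^1_S(2H)|_C)/\Lambda^2\bigr),$$
which kills the image of $U^2$. Its source is an extension of $H^0(K_C^{\otimes2}|_{2\Delta})$ by $H^0(K_C|_\Delta)$. Since $m=o(g)$, the space $H^0(S,2H)$ surjects onto the former. The sections vanishing on $C$ span a subspace of codimension $h^0(C,\Delta)-1$ in the latter, and this is at most $m/5$ by Proposition \ref{clifford}. So $U^2$ has codimension at least $4m/5$.

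\medskip

{\em Step 2. The codimension of $U^2$ is at most $4a$.}
Put $r:=g-a$. By (\ref{eq:pencil}), the system $U$ maps $S$ onto a surface $\Sigma\subset\PP^r$, say of degree $e$. Suppose first that $e\geq 2r-3$. A general codimension two section of $\Sigma$ consists of points in linearly general position in $\PP^{r-2}$, which impose at least $2r-3$ conditions on quadrics. Castelnuovo's count \cite[III.2]{ACGH} gives
$$\dim U^2\geq (r+1)+r+(2r-3)=4r-2=h^0(S,2H)-4a.$$

It remains to exclude $e\leq 2r-4$. Let $\Theta$ be the pull-back of a general hyperplane section to a resolution $\widetilde\Sigma$. By Clifford's theorem $\OO_\Theta(\Theta)$ is non-special, so $g(\Theta)\leq e-r+1$ and $-K_{\widetilde\Sigma}\cdot\Theta\geq 2r-e>0$. Hence $\Sigma$ is not birational to $S$, and $2e\leq H^2=2g-2$. By the theorem of Miyaoka and Mori (\cite{MM}, \cite[II.5.8]{K}), through every point of $\Theta$ there passes a rational curve whose intersection number with $\Theta$ is at most
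$$\frac{4\,\Theta^2}{-K_{\widetilde\Sigma}\cdot\Theta}\leq\frac{4(g-1)}{g+1-2a}<5 .$$
So a very general point of $S$ lies on an irreducible curve whose image has degree at most $4$. Each such curve imposes at most $5$ conditions on $U$, so $\lfloor r/5\rfloor$ of them are contained in a member of $|H|$. One of them, say $\Gamma$, satisfies $\Gamma\cdot C\leq 11$. We are therefore in the elliptic case. Since $\Gamma\cdot C\geq\theta\,(\Gamma\cdot f)$, the curve $\Gamma$ is a general member of $|f|$.

The complete series $|H|_\Gamma|$ embeds $\Gamma$ with degree $k\geq5$, so $\Gamma$ imposes at most $k-1$ conditions on $U$. Thus $H-if$ is effective for $i=\lfloor r/(k-1)\rfloor$. But $(H-if)\cdot L=g-1+k^2-ik<0$, whereas $L$ is nef.

\medskip

The two steps give $l\leq 5a$, a contradiction. \qed

\section{Subsheaves of the conormal sheaf of the surface}\label{sec:conormal}

We introduce the sheaves
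$$\cR:=\Ker\{W\otimes\OO_S\to\cP\},\qquad R_0:=\Ker\{W\otimes\OO_C\to\cP|_C\}.$$
Throughout this section, $T\subset R_0$ is a subbundle of rank $t$ and degree $-\delta$ such that
\begin{equation}\label{eq:hyp}
\liminf \frac tg>0,\qquad \delta\leq 6t+o(g),\qquad \text{every subsheaf of $R_0/T$ has degree}\leq 0 .
\end{equation}
Put $E:=(W\otimes\OO_C)/T$, an extension of $\cP|_C$ by $R_0/T$. Since $H^0(S,H-2C)=0$, the space $W$ injects into $H^0(C,E)$. Let $F$ be the Lazarsfeld-Mukai bundle of $(E,W)$. The composition $F\to W\otimes\OO_S\to\cP$ vanishes along $C$, so it defines a map
$$F\longrightarrow\cP(-C)\quad\text{with kernel}\quad F\cap\cR.$$
The bundle $\cP(-C)$ is an extension of $\OO_S(K_S)$ by $\Omega_S(K_S)$. In case (P) its maximal slope is $O(n)=o(g)$. In case (K) it is semistable of slope zero for every nef class, since $\Omega_S$ is semistable for every ample class \cite[Chapter 9]{H}.

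\begin{lem}\label{torsion}
Let $M\subset F\cap\cR$ be a subsheaf with $F/M$ torsion free, and let $\cB:=(W\otimes\OO_S)/M$. Then the torsion of $\cB$ is a subsheaf of $R_0/T$, and the torsion free quotient of $\cB$ embeds in $(F/M)(C)$.
\end{lem}

\begin{proof}
The kernel of $\cB\to E$ is $F/M$, so the torsion embeds in $E$. It maps to zero in $\cP$, hence also in $\cP|_C$. The inclusion $W\otimes\OO_S(-C)\subset F$ induces a map $\cB(-C)\to F/M$ which is an isomorphism off $C$.
\end{proof}

The rest of the section is devoted to the following statement.

\begin{prop}\label{key}
There is a subsheaf $M\subset F\cap\cR$ such that $F/M$ is torsion free, $\mu_{\max}(F/M)\leq o(g)$, and
$$\rk(M)\geq t-o(g),\qquad w(M)\geq -6t-o(g),\qquad \ch_2(M)\leq -3t+o(g).$$
\end{prop}

\subsection{The case $\gamma\to\infty$}
Here we project from general points of the surface.

\begin{lem}\label{inner}
Let $\sigma>0$ and let $M\subset\cR$ be a subsheaf with $\mu_{\min}(M)\geq-\sigma$. Then
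$$\ch_2(M)+3\rk(M)\leq\Bigl(\frac3\gamma+\frac3\sigma+\frac\sigma h\Bigr)\bigl(-d(M)\bigr).$$
\end{lem}

\begin{proof}
Both sides are additive in exact sequences, and we use induction on the rank. Evaluation at a very general point $x\in S$ is a linear form on $W$. It defines a map $\epsilon:W\otimes\OO_S\to\OO_S$, which is non-zero on $M$ if $M\neq0$. A local section $\sum v_i\otimes\varphi_i$ of $\cR$ satisfies $\sum\varphi_iv_i=0$ and $\sum\varphi_i\,dv_i=0$, hence also $\sum v_i\,d\varphi_i=0$. So the function $\sum v_i(x)\varphi_i$ vanishes doubly at $x$, and
$$J:=\epsilon(M)=\cI_\xi(-D)\subset\cI_x^2,$$
with $\xi$ finite and $D$ effective. Put $e:=D\cdot C$, so that $0\leq e\leq\sigma$. If $x\notin D$, then $\xi$ has length at least $3$. If $x\in D$, then $e\geq\gamma$. In both cases
$$\ch_2(J)+3\leq\frac{e^2}{2h}+\frac{3e}{\gamma},$$
so $J$ satisfies the required inequality.

Let $M':=\Ker\{M\to J\}$. A torsion free quotient $Q\neq0$ of $M'$ yields a quotient of $M$ which is an extension of $J$ by $Q$. Thus $d(Q)\geq-\sigma(\rk(Q)+1)$, and $\mu_{\min}(M')\geq-2\sigma$. By (\ref{eq:bog}), the Harder-Narasimhan factors of $M'$ with slope in $[-2\sigma,-\sigma)$ satisfy the inequality. The remaining factors form a subsheaf of $M'$, to which the induction hypothesis applies.
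\end{proof}

\noindent\emph{Proof of Proposition \ref{key} when $\gamma\to\infty$.}
Choose $\lambda\to\infty$ with $\lambda=o(g)$ and $\lambda\geq\mu_{\max}(\cP(-C))$. Let $F_1\subset F$ be the part of the Harder-Narasimhan filtration with slopes at least $-\lambda$. By (\ref{eq:LM}) and (\ref{eq:bog}),
$$t=\sum r_i(1-y_i)\leq\rk(F_1)+\frac{2\delta}{\lambda},\qquad d(F_1)=O(g),\qquad w(F_1)\geq w(F)=-\delta .$$
Let $M$ and $I$ be the kernel and the image of $F_1\to\cP(-C)$. Then $I$ has rank at most $3$ and slopes in $[-\lambda,\lambda]$, so $|d(I)|\leq3\lambda$ and $w(I)\leq o(g)$. This gives all the assertions except the last. A torsion free quotient $Q\neq0$ of $M$ satisfies $d(Q)+3\lambda\geq-\lambda(\rk(Q)+3)$, so $\mu_{\min}(M)\geq-7\lambda$. Since $d(M)=O(g)$, Lemma \ref{inner} with $\sigma=7\lambda$ gives $\ch_2(M)+3\rk(M)\leq o(g)$. \qed

\subsection{The elliptic case}
We now use slopes with respect to both $L$ and $f$. For real numbers $\alpha,\beta$, consider the additive invariant
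$$\Psi_{\alpha,\beta}(\cG):=k\ch_2(\cG)-\alpha\, c_1(\cG)\cdot f-\beta\, c_1(\cG)\cdot L+\alpha\beta\rk(\cG).$$

\begin{lem}\label{two}
Let $\cG\neq0$ be torsion free, and assume one of the following:
\begin{enumerate}
\item[(i)] $\mu^L_{\min}(\cG)\geq\alpha$ and $\mu^f_{\max}(\cG)\leq\beta$;
\item[(ii)] $\mu^L_{\max}(\cG)\leq\alpha$ and $\mu^f_{\min}(\cG)\geq\beta$.
\end{enumerate}
Then $\Psi_{\alpha,\beta}(\cG)\leq-k\,(c_1(\cG)\cdot f)^2/\rk(\cG)\leq0$.
\end{lem}

\begin{proof}
Let the Harder-Narasimhan factors with respect to $L$ have ranks $r_i$, $L$-slopes $a_1>a_2>\cdots$ and $f$-slopes $b_i$. By Bogomolov's inequality and (\ref{eq:hodge}),
$$\Psi_{\alpha,\beta}(\cG)\leq\sum r_i(a_i-\alpha)(b_i-\beta)-k\sum r_ib_i^2 .$$
In case (i), the numbers $a_i-\alpha$ are non-negative and decreasing, and the initial partial sums of the $r_i(b_i-\beta)$ are non-positive. In case (ii), the numbers $\alpha-a_i$ are non-negative and increasing, and the final partial sums are non-negative. Summation by parts shows that the first sum is non-positive. To the second we apply the Cauchy-Schwarz inequality.
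\end{proof}

Put $\lambda:=\sqrt g$. Call a torsion free sheaf \emph{negative} if it is zero, or if $\mu^L_{\max}\leq-\lambda$ and $\mu^f_{\max}\leq0$. For a torsion free sheaf $\cG$, let $\cG^\circ\subset\cG$ be a subsheaf of minimal rank with $\cG/\cG^\circ$ negative. Extensions of negative sheaves are negative, so $\cG^\circ$ has no non-zero negative quotient.

\begin{lem}\label{three}
Let $\beta\leq0$ and let $\cG$ be a torsion free sheaf without non-zero negative quotients. Suppose there is a subsheaf $\cG'\subset\cG$ with $\mu^L_{\max}(\cG')\leq-\lambda$, such that $\cG/\cG'$ is torsion free and $\mu^f_{\max}(\cG/\cG')\leq\beta$; either sheaf may be zero. Then
$$k\ch_2(\cG)-\beta\,c_1(\cG)\cdot L\leq-\lambda\,c_1(\cG)\cdot f.$$
\end{lem}

\begin{proof}
We prove the stronger inequality $\Psi_{-\lambda,\beta}(\cG)\leq0$ by induction on the rank. If $\mu^f_{\max}(\cG)>\beta$, let $\cG_1$ be the part of the Harder-Narasimhan filtration for $f$ with slopes greater than $\beta$. It lies in $\cG'$, so Lemma \ref{two}(ii) applies to it. The quotient $\cG/\cG_1$ satisfies the hypotheses, with the zero subsheaf in the role of $\cG'$.

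If $\mu^f_{\max}(\cG)\leq\beta$, then $\mu^L_{\max}(\cG)>-\lambda$, for $\cG\neq0$ is not negative. Let $\cG_1$ be the part of the Harder-Narasimhan filtration for $L$ with slopes greater than $-\lambda$. Lemma \ref{two}(i) applies to it. The quotient $\cG/\cG_1$ satisfies the hypotheses, with the whole sheaf in the role of $\cG'$.
\end{proof}

\noindent\emph{Proof of Proposition \ref{key} in the elliptic case.}
For $M\subset W\otimes\OO_S$ we write
$$X(M):=-\ch_2(M),\qquad Y(M):=-c_1(M)\cdot L\geq0,\qquad \varphi(M):=-c_1(M)\cdot f\geq0 .$$
If $M$ has no non-zero negative quotient, Lemma \ref{three} with $\beta=0$ gives
\begin{equation}\label{eq:X}
X(M)\geq-\lambda\varphi(M)/k .
\end{equation}

{\em Step 1. Two bounds coming from $F$.}
Let $M\subset F$ be such that $Q:=F/M$ is torsion free, with $\mu^f_{\max}(Q)\leq0$ and $\mu^L_{\max}(Q)\leq\alpha\leq0$. We claim that
\begin{align}
X+\tfrac12(Y+\theta\varphi)=-w(M)&\leq\delta, \label{eq:A}\\
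X+Y&\leq\delta+k\varphi+(\alpha+k^2)\tau, \label{eq:B}
\end{align}
where $\tau:=\rk(Q)+c_1(Q)\cdot f/k=t-\rk(M)+\varphi/k$. The sheaf $Q(H)$ is generically generated by global sections, and $H=L+\theta f$. So the $H$-slopes of $Q$ lie in $[-h,0]$ and $w(Q)\leq0$, which is (\ref{eq:A}). Moreover $\mu^f_{\min}(Q)\geq-k$. Lemma \ref{two}(ii) with $\beta=-k$, combined with the inequality $-u^2/r\leq 2ku+k^2r$, yields
$$\ch_2(Q)+c_1(Q)\cdot(L-kf)\leq(\alpha+k^2)\tau.$$
Since $\ch_2(F)+c_1(F)\cdot(L-kf)=-\delta$, this is (\ref{eq:B}).

Take $M=F^\circ$ and $\alpha=-\lambda$. From (\ref{eq:X}) and (\ref{eq:A}), and then from (\ref{eq:B}), we obtain
\begin{equation}\label{eq:size}
\varphi(M)=O(1),\qquad Y(M)=O(g),\qquad \rk(M)\geq t-o(g).
\end{equation}

{\em Step 2. The filtration by order of vanishing along the fibres.}
For $i=1,2$, put $W_i:=H^0(S,H-if)$. Then $W_i\otimes\OO_S(-if)$ is the subbundle of $W\otimes\OO_S$ whose fibre at a point consists of the sections vanishing $i$ times along the member of $|f|$ through that point. We obtain saturated subsheaves
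$$\cR_0:=\cR\ \supset\ \cR_1:=\Ker\{W_1\otimes\OO_S(-f)\to\OO_S(H-2f)\}\ \supset\ \cR_2:=W_2\otimes\OO_S(-2f).$$
A general $\Phi\in|f|$ is embedded by $H$ as an elliptic normal curve of degree $k$. Restriction of sections to $\Phi$ gives injections
$$(\cR_0/\cR_1)|_\Phi\hookrightarrow N^\vee_{\Phi/\PP^{k-1}}(1),\qquad (\cR_1/\cR_2)|_\Phi\hookrightarrow\Omega_{\PP^{k-1}}(1)|_\Phi .$$
By Ein and Lazarsfeld \cite{EL}, the normal bundle and the restricted cotangent bundle of an elliptic normal curve are semistable. Therefore
\begin{equation}\label{eq:fibre}
\mu^f_{\max}(\cR_0/\cR_1)\leq-\frac{2k}{k-2},\qquad \mu^f_{\max}(\cR_1/\cR_2)\leq-\frac{k}{k-1}.
\end{equation}

Set $M_{-1}:=F^\circ$ and $M_i:=(M_{i-1}\cap\cR_i)^\circ$ for $i=0,1,2$, with invariants $X_i,Y_i,\varphi_i$. We check by induction that each $M_i$ satisfies (\ref{eq:size}). The sheaf $M_{i-1}/(M_{i-1}\cap\cR_i)$ embeds in $\cP(-C)$ for $i=0$, and in $\cR_{i-1}/\cR_i$ for $i=1,2$. So it has rank at most $k$ and $\mu^f_{\max}\leq0$. Its $L$-degree is at most $0$ for $i=0$, and at most $Y(\cR_i)=O(g)$ for $i=1,2$. Hence $Y(M_{i-1}\cap\cR_i)=O(g)$, and a negative quotient of $M_{i-1}\cap\cR_i$ has rank $O(g/\lambda)$. As $\varphi_i\leq\varphi_{i-1}$, this proves (\ref{eq:size}) for $M_i$.

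The same description shows that each $F/M_i$ is torsion free with $\mu^f_{\max}\leq0$, and that $\mu^L_{\max}(F/M_0)\leq0$. By (\ref{eq:A}), the sheaf $M:=M_0$ has all the required properties, except possibly the last. By (\ref{eq:B}) with $\alpha=0$,
\begin{equation}\label{eq:upper}
X_0+Y_0\leq 6t+o(g).
\end{equation}

{\em Step 3. The lower bound for $X_0$.}
Apply Lemma \ref{three} to $\cG=M_{i-1}/M_i$ and $\cG'=(M_{i-1}\cap\cR_i)/M_i$ for $i=1,2$, with $\beta$ given by (\ref{eq:fibre}). We find
\begin{align}
(k-2)X_0+2Y_0&\geq(k-2)X_1+2Y_1-o(g), \label{eq:1}\\
(k-1)X_1+Y_1&\geq(k-1)X_2+Y_2-o(g)\geq 2kt-o(g). \label{eq:2}
\end{align}
The last inequality follows from (\ref{eq:X}) and from $M_2\subset W_2\otimes\OO_S(-2f)$.

Next consider the globally generated sheaf $\cB':=(W_1\otimes\OO_S)/M_1(f)$. Since $\cB'(-f)$ is a subsheaf of $(W\otimes\OO_S)/M_1$, we may use Lemma \ref{torsion}. By (\ref{eq:hyp}), the torsion of $\cB'$ is zero or a bundle on $C$ of slope at most $k$, so it satisfies $\ch_2\leq0\leq c_1\cdot L$. The torsion free quotient has $\mu^L_{\min}\geq0$ and $\mu^f_{\max}\leq k$, so it satisfies $\ch_2\leq c_1\cdot L$ by Lemma \ref{two}(i). Now $\ch_2(\cB')=X_1+\varphi_1$ and $c_1(\cB')\cdot L=Y_1-k\rk(M_1)$. Thus
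\begin{equation}\label{eq:3}
Y_1-X_1\geq kt-o(g).
\end{equation}
Adding (\ref{eq:2}) and (\ref{eq:3}), and using (\ref{eq:1}), we get $(k-2)X_0+2Y_0\geq3kt-o(g)$. Subtracting twice (\ref{eq:upper}) leaves
$$(k-4)X_0\geq 3(k-4)t-o(g).$$
Since $k\geq5$, we conclude that $X_0\geq 3t-o(g)$. \qed

\section{Stability of the normal bundle}

We first combine the results of the last two sections.

\begin{thm}\label{gap}
If $T\subset R_0$ satisfies (\ref{eq:hyp}), then $\deg(R_0/T)\geq-5\rk(R_0/T)$.
\end{thm}

\begin{proof}
We keep the notation of Section \ref{sec:conormal}. Take $M$ as in Proposition \ref{key} and put $\cB:=(W\otimes\OO_S)/M$. This sheaf maps both to $\cP$ and to $E$, and
\begin{equation}\label{eq:tight}
d(\cB)\leq 6t+o(g),\qquad \tfrac12d(\cB)-\ch_2(\cB)\leq o(g).
\end{equation}

{\em Step 1. The slopes of $\cB$ concentrate near $0$ and $h$.}
By Lemma \ref{torsion}, the torsion of $\cB$ is a bundle on $C$ of non-positive degree, say of rank $\rho$. The Harder-Narasimhan factors of the torsion free quotient have ranks $r_i$ and slopes $x_ih$, with $0\leq x_i\leq1+o(1)$ and $\sum r_ix_i=O(1)$. From (\ref{eq:bog}) and (\ref{eq:tight}) we get
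$$\rho+\frac12\sum r_ix_i(1-x_i)\leq o(1).$$
The terms with $x_i>1$ add up to $o(1)$. Hence $\rho=0$ and $\sum r_ix_i|1-x_i|=o(1)$. Let $\cB_1\subset\cB$ be the part of the filtration with $x_i>\frac12$, and let $m$ be its rank. Then
\begin{equation}\label{eq:m}
d(\cB/\cB_1)=o(g),\qquad mh=d(\cB_1)+o(g)\leq 6t+o(g).
\end{equation}

{\em Step 2. The sheaf $\cB_1$ has rank three and contains almost all sections.}
Let $U$ be the kernel of $W\to H^0(S,\cB/\cB_1)$. Lemma \ref{sections}, applied to $\cB/\cB_1$, gives
$$\dim U\geq\dim W-\rk(\cB)-o(g)\geq t-o(g).$$
The map $U\otimes\OO_S\to\cP$ factors through $\cB_1$. Its generic rank exceeds by one the dimension of the image of $S$ under $U$. Hence $m\geq2$, and $t\geq\frac23g-o(g)$ by (\ref{eq:m}). As $\gamma\geq5$, it follows from (\ref{eq:pencil}) that the image is a surface, so $m\geq3$. Since $t\leq g+O(1)$, inequality (\ref{eq:m}) now forces $m=3$ and $t=g-o(g)$. Thus $U$ has codimension $o(g)$ in $W$.

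\medskip

{\em Step 3. Conclusion.}
Let $E_1\subset E$ be the saturation of the image of $U\otimes\OO_C$. Since $U\otimes\OO_C\to E$ factors through $\cB_1|_C$, we have $\rk(E_1)\leq3$. Enlarge $U$ to the kernel of $W\to H^0(C,E/E_1)$, and let $a=o(g)$ be its codimension. By Proposition \ref{ram}, the map $E_1\to\cP|_C$ is injective, with cokernel of length at most $5a$. So $E/E_1$ has rank $s:=\rk(R_0/T)$ and degree
$$e:=\delta-\deg(E_1)\leq\delta-\deg(\cP|_C)+5a=\deg(R_0/T)+5a .$$
As $\delta\leq6g+o(g)$, we have $e=o(g)$. Proposition \ref{clifford}, applied to $E/E_1$ and $W/U$, gives $a\leq s+e/5$. Therefore $\deg(R_0/T)\geq e-5a\geq-5s$.
\end{proof}

Subbundles of small rank are excluded separately. We write $V:=H^0(C,K_C)$.

\begin{lem}\label{rank}
A non-zero subbundle $T\subset R$ of slope at least $-7$ has rank at least $h/1568$.
\end{lem}

\begin{proof}
Suppose that $t:=\rk(T)<h/1568$. Since $H^0(C,R)=0$, Proposition \ref{clifford} applies to $(V\otimes\OO_C)/T$, which has degree at most $7t$. Alternative (a) gives $t\leq1568\,t^2/h$, which is false. In alternative (b) we have $\gamma\leq7$. So $S$ is a $K3$ surface, and $\pi$ cuts out on $C$ a pencil $P$ of degree at least $5$. The subspace $T_x\subset V$ is the same for all points $x$ of a general divisor of this pencil, hence it consists of forms vanishing doubly at each of them. Thus $T$ lies in the subbundle $H^0(C,K_C\otimes P^{-2})\otimes P^{-2}$ of $V\otimes\OO_C$, and $\mu(T)\leq-10$, a contradiction.
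\end{proof}

Restriction of sections to $C$ induces a map $R_0\to R$. The map $W\to V$ has kernel $H^0(S,K_S)$ and corank $q:=q(S)$. By (\ref{eq:R}), (\ref{eq:P}), Proposition \ref{ram} and the snake lemma, the cokernel $\mathcal C$ of $R_0\to R$ sits in an exact sequence
\begin{equation}\label{eq:coker}
H^0(S,K_S)\otimes\OO_C\longrightarrow K_S|_C\longrightarrow\mathcal C\longrightarrow\OO_C^{\oplus q}\longrightarrow0 .
\end{equation}

\medskip

\noindent\emph{Proof of Theorems \ref{K3} and \ref{surf}(i).}
If $C$ has gonality $k\in\{3,4\}$, its normal bundle in the scroll swept out by the pencil has slope $k(g+k-1)/(k-2)>\mu(N_C)$, see \cite[Section 3]{AFO}. It remains to exclude a sequence of type (K) or (P) for which $K_S\cdot C\geq0$ and $R$ is never stable.

Choose a proper non-zero subbundle $T'\subset R$ of slope $\mu_{\max}(R)$, with rank $t'$ and degree $-\delta'$. Then $\delta'\leq6t'+6$, every subsheaf of $R/T'$ has non-positive degree, and $t'\geq h/1568$ by Lemma \ref{rank}. Let $T\subset R_0$ be the inverse image of $T'$. The cokernel of the injection $R_0/T\to R/T'$ is a quotient of $\mathcal C$. By (\ref{eq:coker}) and the inequality $K_S\cdot C\geq0$, it has non-negative degree. Hence
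$$\rk(R_0/T)\leq\rk(R/T'),\qquad \deg(R_0/T)\leq\deg(R/T').$$
It follows that $\rk(T)\geq t'-q-1$ and $-\deg(T)\leq\delta'+K_S\cdot C$, so $T$ satisfies (\ref{eq:hyp}). Theorem \ref{gap} gives $\deg(R/T')\geq-5\rk(R/T')$. This contradicts $\mu(R/T')\leq\mu(R)<-6$. \qed

\medskip

\noindent\emph{Proof of Theorem \ref{surf}(ii).}
Here $H^0(S,K_S)=0$, so $R_0$ is a subbundle of $R$. The quotient has rank $q+1$ and degree $K_S\cdot C$, which tends to $-\infty$. Hence $R$ is not semistable.

If $S$ is rational, then $R/R_0=K_S|_C=N_{C/S}^\vee\otimes K_C$, and it remains to show that $R_0$ is stable. Its slope is $-6+o(1)$. A proper non-zero subbundle $T\subset R_0$ of slope $\mu_{\max}(R_0)$ would satisfy (\ref{eq:hyp}), by Lemma \ref{rank}. Theorem \ref{gap} would then give $-5\leq\mu(R_0/T)\leq\mu(R_0)$, a contradiction. \qed

\end{document}
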